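# EXACT SOLUTION OF BALANCED BROWNIAN NETWORKS WITH TWO-DIMENSIONAL WORKLOAD

Claude

*Autonomous unpublished manuscript*

We study long-run average cost control of a generalized Brownian network whose workload is two-dimensional and has zero drift. The state space may be any compact convex polyhedron, and the holding cost any convex piecewise linear function. Such a problem need not have a pathwise solution, and its free boundary may be curved. We show that it is nevertheless integrable. An optimal control reflects the workload in a Jordan domain bounded by finitely many analytic arcs. Either that domain is a polygon, or the derivative of its Riemann map satisfies a second-order Fuchsian equation with an explicitly bounded number of singular points. For admission control of two queues in series the equation is hypergeometric, and we obtain the optimal switching curve and the optimal cost in closed form.

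**1. Introduction.** This paper is concerned with the generalized Brownian network of Harrison [8]. Harrison and Williams [12] reduced the control problem for that model to a singular control problem for a workload process. Here we solve the reduced problem for a broad class of networks whose workload has dimension two.

In dimension one, the optimal barriers are found from an ordinary differential equation [10], and the example in [12] is solved in that way. In higher dimensions, explicit solutions have been available when the problem decomposes or has a pathwise solution, as in [11]. Otherwise one faces an elliptic free boundary problem. Soner and Shreve [17] proved regularity for a planar problem with smooth data. Budhiraja and Ross [4], settling a case of a conjecture in [15], described a Lipschitz free boundary for a two-station network through optimal stopping. These results do not give a formula for the boundary. The multistation problems of Wein [19] and of Chevalier and Wein [6] were treated numerically or approximately, and recent work has concentrated on computation [2].

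We show that the planar problem also reduces to an ordinary differential equation, now in the complex domain, provided that the workload has zero drift, the data are piecewise linear and the criterion is average cost. Our main result is Theorem 6.1. It allows any nondegenerate covariance matrix and any number of buffers and controls, and it requires no monotonicity or general position. As an illustration, consider two balanced exponential queues in series, with holding cost rates $h_1\ge h_2>0$ and a penalty for rejecting arrivals. In the coordinate $z=q_1+e^{i\pi/3}q_2$, the optimal admission region of the Brownian model is the image of the upper half-plane under

$$f(\zeta)=C\int_0^\zeta t^{-2/3}\,{}_2F_1(\tfrac23-\delta,\tfrac23+\delta;1;t)\,dt,\qquad \sin^2\pi\delta=\frac34\Big(1-\frac{h_2}{h_1}\Big), \tag{1}$$

where $0\le\delta<\frac13$. Theorem 7.1 gives $C$ and the optimal cost. To our knowledge, no curved optimal boundary for a Brownian network has previously been found in closed form.

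Conformal mapping was applied to reflected Brownian motion in a *given* domain in [9] and [18]. The passage from linear boundary relations between two analytic functions to a Fuchsian equation is due to Polubarinova-Kochina [16], in the theory of groundwater flow; see also [13]. The link between derivatives of the value function and obstacle problems is classical (cf. [4]). What we add is, first, that a single pair of analytic functions linearizes the boundary conditions for all control directions at once. Second, the method of [16] starts from a known finite list of boundary arcs, and here no such list is available. Much of our work goes into proving that the list is finite and bounding its length.

Zero drift is the case of exactly balanced bottlenecks, as in the example of [12]. Our method does not cover nonzero drift or a fixed positive interest rate, although it identifies the limit of the discounted problem as the interest rate vanishes.

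Section 2 describes the model, and Section 3 formulates the control problem and gives a verification theorem. Sections 4 and 5 construct the no-action region and decompose its boundary. Section 6 derives the Fuchsian equation, and Section 7 treats the example. Two technical lemmas are proved in the Appendix.

1.1. *Notation and terminology.* The interior and closure of a set $A$ are $A^\circ$ and $\bar A$. We identify $\mathbb R^2$ with $\mathbb C$, so that $\Delta=4\partial_z\partial_{\bar z}$, and we write $\partial_v$ for the derivative in direction $v$. The upper half-plane is $\mathbb H$, with variable $\zeta$, and a prime means $d/d\zeta$. A linear differential equation with rational coefficients is *Fuchsian* if all its singular points, including $\infty$, are regular. We use the standard theory of such equations [14]. Processes are right continuous with left limits.

**2. Balanced Brownian network.** An admissible control is an adapted process $Y$, on some filtered probability space carrying a Brownian motion $X$ with drift $\theta$, nondegenerate covariance $\Sigma$ and fixed starting point, such that

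$$Z(t)=X(t)+RY(t)\in\mathcal Z\subset\mathbb R^m,\qquad U=KY\text{ is nondecreasing},\qquad U(0)\ge0 .$$

Its cumulative cost is $\xi(t)=\int_0^th(Z(s))\,ds+c\cdot Y(t)$. Our first assumption combines the controllability and no-arbitrage conditions of [12].

ASSUMPTION 2.1. $\{Ry:Ky\ge0\}=\mathbb R^m$, and $\{y:Ky\ge0,\ Ry=0,\ c\cdot y\le0\}=\{0\}$.

ASSUMPTION 2.2. $\mathcal Z$ is a compact convex polyhedron with nonempty interior, and $h$ is a maximum of finitely many affine functions.

Let the rows of $M$ be a basis for the orthogonal complement of $\{Ry:Ky=0\}$, chosen so that $M\Sigma M^T=I$.

ASSUMPTION 2.3. $M$ has two rows, and $M\theta=0$.

By Lemmas 4.2 and 4.3 of [12], there are a matrix $G$ and vectors $\eta,\kappa$ with $MR=GK$ and $c\cdot y=\eta\cdot Ry+\kappa\cdot Ky$. Let $\mathcal U$ be the cone of nonnegative vectors in the range of $K$. Then $U$ has increments in $\mathcal U$, and the workload $W=MZ$ satisfies

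$$W(t)=x+B(t)+GU(t)\in\mathcal W\equiv M\mathcal Z, \tag{2}$$

where $B$ is a standard planar Brownian motion. Conversely, given such $U,W$ and an adapted $\mathcal Z$-valued process $Z$ with $MZ=W$, some admissible $Y$ on an extended probability space produces $(Z,U)$ ([12], Theorem 5.2). Define

$$g(w)=\min\{h(z):z\in\mathcal Z,\ Mz=w\},\qquad \mathcal P=\{p\in\mathbb R^2:p\cdot Gu+\kappa\cdot u\ge0\text{ for all }u\in\mathcal U\}.$$

The function $g$ is convex and piecewise linear. We call the maximal polygons on which it is affine *cells*. The words *edge* and *vertex* refer to these cells, and $N$ is the total number of vertices. There are at most $3N$ edges.

LEMMA 2.1. *The minimum defining $g$ is attained by a continuous function of $w$. The set $\mathcal P$ is a compact convex polygon with nonempty interior.*

PROOF. Triangulate the cells using their vertices, choose a minimizer at each vertex and interpolate linearly. By convexity of $h$, this gives a minimizer everywhere.

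The set $\mathcal P$ is polyhedral, and it is bounded because $G\mathcal U=\mathbb R^2$. If $u\in\mathcal U$ and $Gu=0$, then Lemma 4.4 of [12] provides $y$ with $Ky=u$, $Ry=0$ and $c\cdot y=\kappa\cdot u$. Hence the compact convex set $\{(Gu,\kappa\cdot u):u\in\mathcal U,\sum u_i=1\}$ misses $\{0\}\times(-\infty,0]$. Separation gives $p$ and $\lambda\ge0$ with $p\cdot Gu+\lambda\kappa\cdot u\ge\varepsilon|u|$ on $\mathcal U$ for some $\varepsilon>0$. Since $G\mathcal U=\mathbb R^2$, we have $\lambda>0$, and so $p/\lambda\in\mathcal P^\circ$. $\square$

Let $k$ be the number of sides of $\mathcal P$, and write

$$\mathcal P=\{p:v_j\cdot p+\kappa_j\ge0,\ j=1,\dots,k\},\qquad |v_j|=1 .$$

Each side comes from a generator of $\mathcal U$. Thus displacement in direction $v_j$ is an available control, with unit cost $\kappa_j$.

**3. Brownian control problem.**

DEFINITION 3.1 (*Average cost problem*). Minimize $\limsup_{t\to\infty}t^{-1}E[\xi(t)]$ over admissible controls.

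Given a constant $\gamma$ and a function $V$, we write $\varphi=\gamma-g$ and $u_j=\partial_{v_j}V+\kappa_j$.

DEFINITION 3.2 (*Regular solution*). A regular solution is a pair $(\gamma,V)$, where $V:\mathbb R^2\to\mathbb R$ is convex with a Lipschitz gradient taking values in $\mathcal P$, such that:

(i) the *no-action region* $D=\{x:\nabla V(x)\in\mathcal P^\circ\}$ lies in $\mathcal W$, and $\nabla V:\bar D\to\mathcal P$ is a homeomorphism;

(ii) $\Delta V=2\varphi$ in $D$, and $\Delta V\ge2\varphi$ a.e. in $\mathcal W$;

(iii) $\partial D$ is a countable union of points and regular analytic arcs.

Let $\Gamma_j=\partial D\cap\{u_j=0\}$. The $k$ endpoints of these arcs are called *corners*. Let $\Pi x$ be the point of $\bar D$ at which $\nabla V$ equals $p=\nabla V(x)$. If $q\in\mathcal P$ and $x_\lambda\in\bar D$ has gradient $p+\lambda(q-p)$, convexity gives $(x-x_\lambda)\cdot(q-p)\le0$. Letting $\lambda\downarrow0$, we see that (i) implies

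$$\Pi x-x=\sum_j\ell_jv_j,\qquad \ell_j\ge0,\quad \ell_ju_j(x)=0. \tag{3}$$

THEOREM 3.1. *Let $(\gamma,V)$ be a regular solution. The optimal average cost is $\gamma-\eta\cdot\theta$. It is attained by a control whose workload is continuous, stays in $\bar D$ and satisfies*

$$W=x+B+\sum_jv_jL_j,\qquad \int 1_{\{W\notin\Gamma_j\}}\,dL_j=0, \tag{4}$$

*where the $L_j$ are nonnegative, nondecreasing and continuous after a possible initial jump. There is at most one regular solution, up to adding a constant to $V$.*

PROOF. Put $\check\xi(t)=\int_0^tg(W)\,ds+\kappa\cdot U(t)$. Fix $x_0\in\mathcal W^\circ$ and mollify $\lambda^{-1}V(x_0+\lambda(\cdot-x_0))$, with $\lambda<1$ near 1. This gives smooth approximations of $V$ whose gradients lie in $\mathcal P$ and whose Laplacians are at least $2\varphi-o(1)$ on $\mathcal W$. Apply Itô's formula to them. By the definition of $\mathcal P$, the change caused by the control, plus its cost, is nonnegative. In the limit, every admissible control satisfies

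$$E[\check\xi(t)+V(W(t))]\ge V(x)+\gamma t. \tag{5}$$

To construct (4), let $W^n$ have the increments of $B$, except that at times $0,1/n,2/n,\dots$ it is replaced by its image under $\Pi$. Let $L^n_j$ accumulate the coefficients in (3). For $p\in\mathcal P$, let $V_p\ge0$ be $V$ minus its supporting affine function of slope $p$. By (3) and the bound on $\Delta V$,

$$V_p(W^n(t))+\sum_j(\kappa_j+p\cdot v_j)L_j^n(t)-Ct$$

is a supermartingale, with $C$ independent of $n$ and $p$. Taking $p\in\mathcal P^\circ$ bounds $E[L^n(t)]$, so the measures $dL^n$ are tight in the vague topology. Taking $p=\nabla V(W^n(S))$ at a bounded stopping time $S$ gives $E[V_p(W^n(S+\varepsilon))]\le C\varepsilon$. Now $V_p\circ\Pi\le V_p$, and on $\bar D$ the function $V_p$ vanishes only where $\nabla V=p$. By compactness and Aldous's criterion [1], the continuous processes $\Pi W^n$ are tight. Also $W^n-\Pi W^n\to0$ locally uniformly.

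A joint limit $(W,B,L)$ satisfies (4), and $B$ is a Brownian motion for its filtration. At any point the active directions $v_j$ are linearly independent. Continuity of $W$ therefore implies continuity of $L$.

By (iii) and the occupation time formula, $W$ spends zero time on $\partial D$. Apply Itô's formula to mollifications of $V$ and pass to the limit. Since $u_j=0$ on $\Gamma_j$, equality holds in (5). Finally,

$$\xi(t)\ge\check\xi(t)+\eta\cdot(Z(t)-X(t)),$$

with equality when $Z$ is obtained from $W$ by the selection in Lemma 2.1. This proves optimality.

A second regular solution $\tilde V$ must have the same $\gamma$. Start (4) at a point $x$ maximizing $\tilde V-V$ on $\bar D$. By (5), $E[(\tilde V-V)(W(t))]\ge(\tilde V-V)(x)$, so the maximum is also attained in $D$. Since $\tilde V-V$ is subharmonic in $D$, it is constant there. By (i), the two no-action regions agree. Each solution is the envelope of its tangent planes over that region, so $\tilde V-V$ is constant. $\square$

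**4. The no-action region.** Let $V_\alpha(x)$, $x\in\mathcal W$, be the optimal cost for (2) when $d\check\xi$ is discounted at rate $\alpha>0$. By Proposition 2.1 and Theorem 2.1(i) of Atar, Budhiraja and Williams [3], $V_\alpha$ is finite and is a constrained viscosity solution of its dynamic programming equation. In particular:

(a) $\frac12\Delta V_\alpha\ge\alpha V_\alpha-g$ in $\mathcal W^\circ$, in the viscosity and hence the distributional sense;

(b) if $\psi\in C^2$, $V_\alpha-\psi$ has a local minimum relative to $\mathcal W$ at $x\in\mathcal W$, and $\nabla\psi(x)\in\mathcal P^\circ$, then $\frac12\Delta\psi(x)\le\alpha V_\alpha(x)-g(x)$.

A control of finite cost is integrable, by the last inequality in the proof of Lemma 2.1. Replacing it by its conditional expectation given $B$ preserves admissibility and does not increase the cost. Controls can therefore be averaged on one probability space, and $V_\alpha$ is convex. An initial jump gives $V_\alpha(x)\le V_\alpha(x+Gu)+\kappa\cdot u$, so subgradients at interior points lie in $\mathcal P$.

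For $\alpha\le1$, the functions $\alpha V_\alpha$ are uniformly bounded above by (a). They are bounded below because $\kappa\cdot U\ge-p\cdot GU$ for $p\in\mathcal P$. Hence along some sequence $\alpha\downarrow0$ we have $\alpha V_\alpha\to\gamma$ and $V_\alpha-\min V_\alpha\to V$ uniformly. Properties (a) and (b) pass to $V$, with right-hand side $\varphi$. In this section and the next we show that $(\gamma,V)$ is a regular solution.

LEMMA 4.1. *The function $V$ has a convex extension to $\mathbb R^2$ with Lipschitz gradient in $\mathcal P$. The set $D=\{\nabla V\in\mathcal P^\circ\}$ is a connected open subset of $\mathcal W^\circ$. In $D$, the Hessian is positive definite and $\Delta V=2\varphi$. The map $\nabla V:D\to\mathcal P^\circ$ is a diffeomorphism.*

PROOF. Provisionally, let $D$ consist of the points $x\in\mathcal W$ at which $V$ has a subgradient $p\in\mathcal P^\circ$. Suppose such an $x$ lies on $\partial\mathcal W$. Choose a nonzero affine function $\ell\ge0$ on $\mathcal W$ with $\ell(x)=0$. Then $\psi(y)=p\cdot y-\varepsilon\ell(y)+C\ell(y)^2$ violates (b) for small $\varepsilon$ and large $C$. Similarly, if $x$ is interior and has a second subgradient $q$, then

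$$\psi(y)=\tfrac12(p+q)\cdot y+C\big((p-q)\cdot(y-x)\big)^2$$

violates (b). Thus $V$ is differentiable on $D\subset\mathcal W^\circ$, and $D$ is open by upper semicontinuity of the subdifferential. By (a) and (b), $\Delta V=2\varphi$ in $D$, so $V$ is locally $C^{2,\beta}$ there for all $\beta<1$.

The map $\nabla V:D\to\mathcal P^\circ$ is proper and onto, with convex fibers. Hence $D$ is connected. For a unit vector $e$, the function $\partial_e^2V$ is nonnegative, and it is superharmonic because $\varphi$ is concave. If it vanished identically, each fiber would contain a whole line. It is therefore positive, and $\nabla V$ is a diffeomorphism.

The Hessian is bounded on $D$, so the conjugate $V^*(p)=\max_{x\in\mathcal W}(p\cdot x-V(x))$ is strongly convex on $\mathcal P$. The required extension is $\max_{p\in\mathcal P}(p\cdot x-V^*(p))$. $\square$

In particular, $\varphi>0$ on $D$. Since $u_j\ge0$ is nondecreasing in direction $v_j$,

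$$u_j(x)=0\quad\Longrightarrow\quad\nabla V\text{ is constant on }x-\mathbb R_+v_j. \tag{6}$$

Let $O_j=\{x:u_i(x)>0\text{ for all }i\ne j\}$ and $a_j=2\partial_{v_j}\varphi$. The function $a_j$ is constant in each open cell.

LEMMA 4.2. *In $O_j\cap\mathcal W^\circ$ we have $\Delta u_j=a_j1_D$.*

PROOF. Drop the index $j$, and use orthonormal coordinates $(t,s)$ with $s$ along $v$. Consider a closed rectangle in $O_j\cap\mathcal W^\circ$ with lower side $s=s_0$. There $D=\{u>0\}$, and $\{u=0\}$ has the form $\{s\le b(t)\}$. By (6), $\Delta V$ equals $d(t)\equiv\frac d{dt}V_t(t,s_0)$ a.e. on the latter set. Thus

$$0\le\Delta V-2\varphi=(d(t)-2\varphi)1_{\{s\le b(t)\}} .$$

Differentiating in $s$ gives $\Delta u=a1_D-\mu$, where $\mu\ge0$ is the measure $(d(t)-2\varphi(t,b(t)))\,dt$ on the graph of $b$. On the other hand, Kato's inequality gives $\Delta(u-\varepsilon)^+\ge a1_{\{u>\varepsilon\}}$. Letting $\varepsilon\downarrow0$ yields $\mu=0$. $\square$

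Consequently $u_j$ is locally $C^{1,\beta}$ in $O_j\cap\mathcal W^\circ$ for all $\beta<1$, with $\nabla u_j=0$ off $D$. This regularity extends up to any open segment of $\partial\mathcal W$ in $O_j$, because $u_j$ vanishes on such a segment. The strong maximum principle gives

$$a_j>0\text{ in any open cell that meets }O_j\cap\partial D. \tag{7}$$

LEMMA 4.3. *The map $\nabla V:\bar D\to\mathcal P$ is a homeomorphism.*

PROOF. For $p\in\partial\mathcal P$, let $C_p$ be the convex set $\{\nabla V=p\}$. The set $\bar D\cap C_p$ is the cluster set at $p$ of the inverse of $\nabla V|_D$, so it is nonempty, compact and connected. Suppose that it is not a single point.

It then contains a segment $\sigma$. This is clear if $C_p$ has empty interior. Otherwise $\bar D\cap C_p$ is an arc of $\partial C_p$. By (a), $\varphi\le0$ on $C_p\cap\mathcal W^\circ$, so the arc lies in $\partial\mathcal W\cup\{\varphi=0\}$. That set is covered by finitely many lines, since $\varphi$ is concave, piecewise linear and somewhere positive.

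Choose $x_0$ inside $\sigma$, avoiding vertices and edges transversal to $\sigma$. There is a small open half-disc $B^+$ centered at $x_0$, with diameter in $\sigma$, that lies in one cell, misses $C_p$ and contains points of $D$ tending to $x_0$. We claim that $D$ contains a half-disc in $B^+$ with diameter in $\sigma$.

At a point of $B^+\setminus D$, some $u_j$ that vanishes on $C_p$ is zero. Then $v_j$ is parallel to $\sigma$, since otherwise the ray in (6) would meet $\sigma$. At most one index $j$ qualifies. Hence either $B^+\subset D$, or $B^+\subset O_j$ and, by (7), $a_j=a>0$ there.

In the latter case we use the usual nondegeneracy argument (cf. [5]), with coordinates $(t,s)$ centered at $x_0$ and $t>0$ on $B^+$. If the claim fails, then for small $r$ the zeros of $u_j$ in $B^+$ accumulate at $(0,2r)$. By (6), $u_j$ vanishes on segments $\{t_n\}\times[-r,r]$ with $t_n\downarrow0$. Choose $(t^*,s^*)\in D$ with $0<t^*<t_n$ and $|s^*|<r/2$. The function $u_j-\frac a2(s-s^*)^2$ is harmonic in $D\cap((0,t_n)\times(-r,r))$ and positive at $(t^*,s^*)$. For large $n$ it is nonpositive on the boundary of that set, because $u_j\le Ct_n$. This contradiction proves the claim.

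On the half-disc just found, $\Delta V$ is affine and $V$ has affine Cauchy data on the diameter. Take coordinates $(t,s)$ with $t=0$ on $\sigma$. Uniqueness for the Cauchy problem shows that $V$ is an affine function plus $t^2(c_0+c_1s+c_2t)$. Then $V_{ss}=0$, contrary to Lemma 4.1. $\square$

Thus $D$ is a Jordan domain and (3) holds. If $x\in\Gamma_j$ is not a corner, then $x+\varepsilon v_j\in D$ for small $\varepsilon>0$. By (6), each line parallel to $v_j$ meets $\Gamma_j$ at most once.

If $x\in O_j\cap\mathcal W^\circ$, the segment from $x$ to $\Pi x$ lies in the same set. The identity $\mu=0$ in the proof of Lemma 4.2 therefore gives the first statement below, and the second follows because $u_j\in C^1$:

$$\Delta V=2\varphi\circ\Pi\quad\text{and}\quad V\in C^2\qquad\text{in }O_j\cap\mathcal W^\circ. \tag{8}$$

**5. Decomposition of the boundary.** Let $f:\mathbb H\to D$ be conformal. It extends to a homeomorphism of the closures. We use the same letter for a function on $D$ and its composition with $f$. In a given cell, write $\varphi=\varphi_0+bz+\bar b\bar z$ and define

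$$F=2V_{zz}-b\bar z. \tag{9}$$

Since $2V_{z\bar z}=\varphi$, the function $F$ is bounded and holomorphic in the part of $D$ inside that cell. Suppressing the index $j$, we have

$$2u_z=\Phi+\tfrac a2\bar z,\qquad\text{where }\Phi=vF+\bar v(\varphi_0+bz).$$

A *piece* is an open subarc of some $\Gamma_j$ that lies in one open cell (a *free piece*) or in one open edge (a *straight piece*). On a free piece $\nabla u=0$, that is,

$$\Phi+\tfrac a2\bar f=0,\qquad a>0. \tag{10}$$

On a straight piece through $z_0$ with direction $\tau$, we have $\partial_\tau u=0$, so

$$\operatorname{Im}\big[\bar\tau(f-z_0)\big]=0,\qquad \operatorname{Re}\big[\tau(\Phi+\tfrac a2\bar f)\big]=0. \tag{11}$$

In either case, an invertible complex affine transformation of the pair $(f,F)$ is real on the corresponding interval. Hence the pair continues analytically across that interval by Schwarz reflection.

The next lemma is proved in Appendix A.2.

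LEMMA 5.1. *Let $x_0$ be a corner with $\varphi(x_0)>0$. The arcs meeting there can be labeled $\Gamma_1,\Gamma_2$ so that, near $x_0$, $\Gamma_2$ is a segment of $\partial\mathcal W$, and either $\Gamma_1$ is also such a segment or $v_1$ is parallel to $\Gamma_2$.*

LEMMA 5.2. *The curve $\partial D$ consists of finitely many pieces and their endpoints.*

PROOF. By compactness, it suffices to show that a piece abuts each $x_0\in\partial D$ on each side. We may assume that $x_0$ lies on an edge, that $x_0=0=f(0)$, and that the side in question is $f((0,\rho))\subset\Gamma_j$ with $\rho$ small. Near 0 the cells are sectors. Consider

$$\psi_j=x\cdot\nabla u_j-2u_j,$$

the function that appears in Weiss's monotonicity formula [20]. Since $a_j$ is homogeneous of degree zero, $\psi_j$ is harmonic in $D$ near 0, even across edges. It is bounded and vanishes continuously on $\Gamma_j$ near 0, because there either $\nabla u_j=0$ or $x$ is tangent to $\partial\mathcal W$. So $\Psi_j=\partial_\zeta\psi_j$ is holomorphic, extends across $f^{-1}(\Gamma_j)$ and is purely imaginary there.

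We claim that, for small $\rho$, either $\Psi_j\equiv0$ or $\Psi_j$ has no zero in $(0,\rho)$. If 0 is not a corner, this holds because $\Psi_j$ is analytic at 0. If $\Gamma_j$ meets $\Gamma_i$ at 0, then by Lemma A.1 it suffices that $\Psi_j$ take values in a line through the origin along $\Gamma_i$. Subtract from $V$ its tangent plane at 0. There are two cases.

Suppose $\varphi(0)=0$. Then $x\cdot\nabla V-3V$ is harmonic, and $\psi_i,\psi_j$ are its derivatives in directions $v_i,v_j$. Therefore $\Psi_j=(v_j/v_i)\Psi_i$, as required.

Suppose $\varphi(0)>0$. By Lemma 5.1 we need only consider $j=1$, $i=2$, with $\Gamma_2$ straight and parallel to $v_1$. By reflection $V$ is smooth up to $\Gamma_2\setminus\{0\}$, and there $\partial_{v_2}u_1=\partial_{v_1}u_2=0$. Hence

$$\partial_{v_2}\psi_1=(x\cdot\nabla-1)\partial_{v_2}u_1=0\qquad\text{on }\Gamma_2\setminus\{0\}.$$

Since $f'$ has constant argument along $\Gamma_2$, the claim follows.

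On a free piece, (10) gives

$$\Psi_j=\tfrac12(f\Phi'-\Phi f')=\tfrac{ia}2|f|^2(\arg f)',\qquad a>0 .$$

If $\Psi_j\equiv0$, then $\arg f$ is constant on free pieces, so the arc cannot pass between an open cell and an edge. Otherwise $\arg f$ is strictly monotone on all free pieces, always in the same sense. It is also bounded, because $\bar D$ omits the open ray in direction $-v_j$. The arc can therefore cross sectors only finitely often. In both cases it eventually stays in one open cell or on one edge. $\square$

Lemmas 4.1, 4.3 and 5.2 verify Definition 3.2. With the uniqueness in Theorem 3.1, we obtain the following.

THEOREM 5.1. *The pair $(\gamma,V)$ is a regular solution. Moreover, $\alpha V_\alpha\to\gamma$ and $V_\alpha-\min V_\alpha\to V$ uniformly on $\mathcal W$ as $\alpha\downarrow0$.*

**6. The Fuchsian equation.**

6.1. *Derivation.* On an edge, $\bar z$ is a complex affine function of $z$. Since $V_{zz}$ is continuous in $D$, the function (9) of one cell continues across an edge as that of the next cell plus an affine function of $z$. Thus $F$ continues analytically through $D$ minus the vertices, and its branches differ by affine functions of $z$. The functions

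$$Q=f'F''-f''F'=F_{zz}\,(f')^3,\qquad P=f''F'''-f'''F''$$

are therefore single valued. Both $f'$ and $F'$ satisfy

$$Qy''-Q'y'+Py=0. \tag{12}$$

We normalize $f$ so that $f(\infty)$ lies inside a piece. If $Q\not\equiv0$, a generic choice of that point gives $Q\sim\text{const}\cdot\zeta^{-6}$ at $\infty$.

LEMMA 6.1. *Suppose $Q\not\equiv0$. Then $Q'/Q$ and $P/Q$ are real rational functions, and (12) is Fuchsian. The order of $Q$ is at least $-3$ at the endpoints of pieces and at least $-1$ at vertices in $D$. The sum of all orders is $-6$, if points of $\mathbb H$ are counted twice and real points once.*

PROOF. By (10) and (11), $P$ and $Q$ continue across each piece, and on it they are real multiples of one constant. Near an endpoint of a piece, a branch of $(f,F)$ is bounded, since $D$ omits a ray issuing from that point. Cauchy's estimates give

$$|Q|\le C(\operatorname{Im}\zeta)^{-3},\qquad |P|\le C(\operatorname{Im}\zeta)^{-5}.$$

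By Lemma A.1, $Q$ has a real order at least $-3$ there, and both quotients are meromorphic.

At a vertex $z_0\in D$, Hölder continuity of $V_{zz}$ and Cauchy's estimate give $F_{zz}=O(|z-z_0|^{-3/2})$. So $Q$ has at most a simple pole, and $P$ is meromorphic. By reflection, the quotients are meromorphic on the sphere, hence rational.

Finitely many reflections show that each branch of $(f,F)$ is bounded in any sector at a singular point. All solutions of (12) thus have at most polynomial growth there, so the singular point is regular. The orders of $Q$ are the residues of $Q'/Q$, and their sum is $-6$ by the behavior at $\infty$. $\square$

6.2. *Counting the singular points.* Call a point of $\Gamma_j$ *special* if it is a corner or lies on a line through a vertex parallel to $v_j$. There are at most $n\equiv k(N+1)$ special points, and they divide $\partial D$ into at most $n$ open *stretches*. Each stretch lies in an open strip parallel to $v=v_j$ that contains no vertex. The edges meeting that strip cross it completely and are linearly ordered.

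A *contact point* is a point of a stretch that is an endpoint of a maximal free piece. Consecutive contact points of a stretch are joined by a single piece. We may assume that $f(\infty)$ is not special.

LEMMA 6.2. *The derivative $f'$ has no zero on a piece. If there is a contact point, then $Q\not\equiv0$. At a contact point the boundary is tangent to the edge, and $Q$ has order $-1$ or nonnegative order. If the order is $-1$ and both adjacent pieces are free, the boundary crosses the edge.*

PROOF. On a straight piece, $f'\neq0$ by reflection. Let $f(0)=0$ be a contact point or a point of a free piece, so that $\nabla u(0)=0$. The function $\partial_v^2V=\partial_vu$ is positive and superharmonic on $\mathbb H$, and $\nabla u$ is Hölder continuous with exponent $\frac34$. Hopf's lemma gives

$$c\varepsilon\le\partial_vu(f(i\varepsilon))\le C|f(i\varepsilon)|^{3/4}\qquad\text{for small }\varepsilon>0. \tag{13}$$

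This excludes zeros of $f'$ on free pieces.

At a contact point, rotate so that the edge is the real axis, and write $z=x+iy$. The function

$$\Lambda=u_y+iu_x-ay=i\Phi+\tfrac{ia}2z$$

is holomorphic in $D$ near 0, including across the edge, and it is real on $\partial D$. So it is analytic in $\zeta$ at 0, with $\Lambda(0)=0$. Moreover,

$$ivQ=f'\Lambda''-f''\Lambda'=(f')^2(\Lambda'/f')'. \tag{14}$$

On a free piece $\Lambda=-ay\ne0$. Thus $\operatorname{Im}f=-c_\pm\Lambda$ for small $\pm\zeta>0$, where $c_\pm$ equals $1/a$ on a free piece and 0 on a straight one. By reflection,

$$f=A-ic_+\Lambda+\frac{c_+-c_-}\pi\,\Lambda\log\zeta, \tag{15}$$

where $A$ is analytic at 0 and real on the real axis.

Suppose first that $\Lambda'(0)\ne0$, so that $\Lambda$ changes sign. Either exactly one adjacent piece is straight, or the boundary crosses the edge. In the latter case $a$ changes, since the edge is not parallel to $v$. Hence $c_+\ne c_-$, and (14) and (15) show that $Q$ has a simple pole.

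Suppose next that $\Lambda'(0)=0$. Then (13) forces $A'(0)\ne0$. The logarithms cancel in (14), so $Q$ is bounded.

In both cases $\Lambda'/f'\to0$ as $\zeta\to0$. This proves tangency. Since $\Lambda\not\equiv0$, it also shows that $Q\not\equiv0$. $\square$

LEMMA 6.3. *Between consecutive contact points of a stretch, $Q$ has at least one zero. It has at least two if the points lie on the same edge.*

PROOF. On a free piece, (10) gives

$$-ivQ=a|f'|^2(\arg f')'. \tag{16}$$

The piece is a graph in direction $v$, so its tangent angle $\arg f'$ stays in an interval of length $\pi$. At each end the angle tends to that of the edge.

If both ends are on the same edge, the angle takes values on both sides of its common end value. It therefore has two interior extrema. If the piece runs from the lower edge of a cell to the upper one, the angle exceeds its initial value somewhere and exceeds its final value somewhere. It therefore has an interior maximum. The descending case gives a minimum.

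On a straight piece, $u_y$ vanishes at both ends but not identically. So $\Lambda'/f'=u_{xy}$ takes both signs, while it tends to 0 at both ends. By (14), $Q$ has two zeros. $\square$

We can now state and prove the main result.

THEOREM 6.1. *Under Assumptions 2.1–2.3, the optimal average cost is $\gamma-\eta\cdot\theta$, and it is attained by reflecting the workload in the Jordan domain $D$, in direction $v_j$ on $\Gamma_j$. The boundary of $D$ consists of at most $60kN^2$ analytic arcs, on each of which (10) or (11) holds. Furthermore, one of the following is true.*

(i) *The domain $D$ is a polygon with at most $k(N+1)$ sides, so $f$ is a Schwarz–Christoffel map.*

(ii) *The functions $f'$ and $F'$ form a fundamental system for a second-order Fuchsian equation with real rational coefficients and at most $60kN^2$ singular points.*

PROOF. The first assertion follows from Theorems 3.1 and 5.1. If $Q\equiv0$, there are no contact points by Lemma 6.2, and every stretch is a segment by (16). This is case (i).

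Suppose $Q\not\equiv0$. By Lemma 6.1, only the counts remain. List the contact points of a stretch in order. Call one of them, other than the last, *good* if $Q$ has a pole there and the next point lies on a different edge. Call it *bad* otherwise, and let $\nu$ be the number of bad points.

By Lemmas 6.2 and 6.3, the orders of $Q$ on the stretch add up to at least $\nu-1$. Along a run of good points the boundary crosses edges in monotone order. Hence the stretch has at most $3N(\nu+1)$ contact points. Summing over stretches and using Lemma 6.1, we obtain

$$-6\ge-3n-2N+\sum(\nu-1).$$

Thus $\sum(\nu+1)\le5n+2N\le6n$, and there are at most $18nN$ contact points. This bounds the number of arcs.

The negative orders of $Q$ have total size at most $3n+2N+18nN$. That number therefore also bounds its remaining zeros on the sphere. Every singular point of (12) is one of these zeros, is $\infty$, or corresponds to a special point, a contact point, an interior vertex or its mirror image. The total is at most $36nN+4n+4N+1$, which is less than $60kN^2$ because $k,N\ge3$. $\square$

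REMARK 6.1. By (9) and the equation $\Delta V=2\varphi$, the second solution $F'$ gives $V$ by quadratures. Relations (10) and (11) give the continuation of $(f',F')$ across each arc in terms of the network data. What remains is to find the arrangement of the arcs and a bounded number of real parameters. By Theorem 3.1, any choice that yields a regular solution is the correct one. As with Schwarz–Christoffel maps, the parameters must in general be computed numerically, but they can be explicit when there are three singular points.

**7. An example.** Consider two single-server queues in series, with Poisson arrivals and exponential services, all at unit rate. The system manager may idle either server, and may reject arrivals at a cost $\kappa>0$ each. The holding cost rates are $h_1\ge h_2>0$. Qualitative properties of optimal admission rules for such systems were studied in [7]. The Brownian model is

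$$Z_1=X_1+Y_1-Y_3,\qquad Z_2=X_2-Y_1+Y_2,\qquad \theta=0,\qquad \Sigma=\begin{bmatrix}2&-1\\-1&2\end{bmatrix},$$

with $Y$ nondecreasing and $c=(0,0,\kappa)$. We take $\mathcal Z=\{q\ge0:q_1+q_2\le r\}$. Since $\gamma$ is nonincreasing in $r$ and $\bar D\subset\{g\le\gamma\}$, the region $\bar D$ misses the outer side once $r$ is large. We assume this. The coordinate $z=q_1+\omega q_2$, where $\omega=e^{i\pi/3}$, is a constant multiple of the normalized workload.

Let $\delta$ be as in (1), put $d_\pm=\frac23\pm\delta$, and write $(d)_l$ for the rising factorial. Define

$$A_0=\sum_{l\ge0}\frac{(d_-)_l(d_+)_l}{(l!)^2(l+\frac13)},\qquad B_0=\frac{\Gamma(\frac13)\Gamma(\frac13-\delta)\Gamma(\frac13+\delta)}{\Gamma(\frac23)\Gamma(d_-)\Gamma(d_+)},$$

$$K_0=\frac{A_0B_0}2-\frac{9\sqrt3\,\Gamma(\frac23)^2}{4\pi\,\Gamma(\frac43)}\sum_{l\ge0}\frac{(d_-)_l(\frac23)_l(d_+)_l}{(\frac43)_l^3}.$$

THEOREM 7.1. *It is optimal to idle a server only when its queue is empty, and to reject arrivals on the curve $f([1,\infty])$, where $f$ is given by (1) with $C=\sqrt{\kappa/(h_2K_0)}$. This curve joins the points $q=(CA_0,0)$ and $q=(0,CB_0)$. The optimal average cost is*

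$$\gamma=B_0\sqrt{h_2\kappa/K_0}.$$

PROOF. Let subscripts on $V$ denote derivatives in $q$. Up to positive factors, $u_1=V_1-V_2$, $u_2=V_2$ and $u_3=\kappa-V_1$. Since $a_1,a_2\le0$, (7) puts $\Gamma_1$ and $\Gamma_2$ on the axes. Each $v_j$ points into $D$ along $\Gamma_j$. Hence $\Gamma_2=[0,A]$ and $\Gamma_1=[0,\omega B]$ for some $A,B>0$, and $\Gamma_3$ is free. We now normalize $f$ so that $0,1,\infty$ map to $0,A,\omega B$.

In $D$ we have $V_{11}-V_{12}+V_{22}=\gamma-h_1q_1-h_2q_2$. In place of $F$ we may use the bounded holomorphic function

$$\Lambda=V_{11}-\omega V_{12}+h_1q_1,$$

which is an affine combination of $F$ and $z$. The boundary relations become

$$\begin{aligned}
&f\in\mathbb R,&&\Lambda\in\mathbb R&&\text{on }(0,1),\\
&f-\Lambda/h_1\in\omega\mathbb R,&&\Lambda\in\mathbb R&&\text{on }(1,\infty),\\
&f\in\omega\mathbb R,&&\Lambda-\gamma+h_2\bar\omega f\in\omega\mathbb R&&\text{on }(-\infty,0).
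\end{aligned} \tag{17}$$

So $\operatorname{Im}(\Lambda'/f')$ equals 0 on $(0,1)$ and $\sqrt3h_2/2$ on $(-\infty,0)$. In particular, $f'$ and $\Lambda'$ are independent, and case (ii) of Theorem 6.1 applies.

Suppose a vector $y$ of two independent solutions is real to the right of a singular point, and $Ty$ is real to the left. By reflection, the exponents are congruent modulo 1 to the roots of $\det\operatorname{Im}(e^{i\pi\lambda}T)=0$. By (17), these equations at $0,1,\infty$ are respectively

$$\sin^2\pi(\lambda-\tfrac13)=0,\qquad \sin\pi\lambda\,\sin\pi(\lambda+\tfrac13)=0,\qquad \sin\pi\lambda\,\sin\pi(\lambda+\tfrac13)=\frac{3h_2}{4h_1}.$$

Write the exponents as $\lambda-1$ at 0 and 1, and as $\lambda+1$ at $\infty$. Boundedness of $f$ and $\Lambda$ forces $\lambda>0$. The least possible values are

$$(\tfrac13,\tfrac13),\qquad(\tfrac23,1),\qquad(\tfrac13-\delta,\tfrac13+\delta),$$

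and they add up to 3. Fuchs's relation says that the sum is 3 minus the number of other zeros of the Wronskian. So these are the actual values, and there are no further singular points. It follows that $\zeta^{2/3}f'$ solves the hypergeometric equation with parameters $(d_-,d_+;1)$. This function is analytic at 0, because $D$ is a sector of angle $\pi/3$ there. This proves (1) for some $C>0$.

Termwise integration gives $A=CA_0$, and the Mellin transform of ${}_2F_1$ gives $B=CB_0$. By (6), $V$ is affine on a cone at $\omega B$ whose interior meets $\mathcal W^\circ$. Hence $\varphi(\omega B)=0$, that is, $\gamma=h_2CB_0$.

It remains to find $C$. The function $\Lambda$ has limits at 0 and 1, and (17) gives $\Lambda(0)=\gamma$ and $\Lambda(1)=h_1A$. Put $J=f\Lambda'-(\Lambda-\gamma)f'$. Integration by parts along $\Gamma_2$ yields

$$\kappa=\int_0^AV_{11}\,dq_1=\int_0^1(\Lambda-h_1f)f'\,d\zeta=\frac{\gamma A}2-\frac12\int_0^1J\,d\zeta. \tag{18}$$

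The exponents show that

$$f'\Lambda''-f''\Lambda'=Q_0\,\zeta^{-7/3}(1-\zeta)^{-4/3}$$

for a constant $Q_0$. The jump of $\operatorname{Im}(\Lambda'/f')$ at 0 gives $Q_0=\sqrt3h_2C^2/(2\pi)$. Direct differentiation shows that $J$ satisfies the monic equation for $f'$, with this Wronskian as right-hand side. Writing $J=\zeta^{-2/3}(1-\zeta)^{-1/3}y$ and $\vartheta=\zeta\,d/d\zeta$, we get

$$\vartheta^2y-\zeta(\vartheta+1-d_-)(\vartheta+1-d_+)y=Q_0\zeta^{1/3},\qquad y(0+)=0 .$$

The unique solution is

$$y=9Q_0\sum_{l\ge0}\frac{(d_-)_l(d_+)_l}{(\frac43)_l^2}\,\zeta^{l+1/3}.$$

Termwise integration in (18) now gives $\kappa=h_2C^2K_0$. $\square$

REMARK 7.1. When $h_1=h_2=h$, Watson's ${}_3F_2$ summation gives $2A_0=B_0=(\Gamma(\frac13)/\Gamma(\frac23))^3$. The optimal rule then tolerates exactly twice as many jobs when they are all at the second station as when they are all at the first. Summing the series for $K_0$ gives $\gamma\approx2.257\sqrt{h\kappa}$. By comparison, a cap $r$ on the total population gives a uniform stationary distribution and cost $2hr/3+2\kappa/r$, whose minimum is about $2.309\sqrt{h\kappa}$.

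## APPENDIX

**A.1. Complex analysis lemma.**

LEMMA A.1. *Let $\Psi\not\equiv0$ be holomorphic in $\{\zeta\in\mathbb H:|\zeta|<\rho\}$, with $|\Psi|\le C(\operatorname{Im}\zeta)^{-l}$. Suppose that $\Psi$ extends continuously to $(-\rho,0)$ and $(0,\rho)$ and maps each into a line through the origin. Then $\Psi=\zeta^\lambda\Psi_0$, where $\lambda\ge-l$ is real and $\Psi_0$ is analytic and nonzero at 0. We call $\lambda$ the order of $\Psi$.*

PROOF. For suitable real $\beta$ and $\mu\ge0$, the function $\tilde\Psi=e^{i\beta}\zeta^\mu\Psi$ is real on both intervals. It extends by reflection to the punctured disc. Averaging the subharmonic function $\log|\tilde\Psi|$ over the disc with center $\zeta$ and radius $|\zeta|/2$ gives $|\tilde\Psi(\zeta)|\le C|\zeta|^{-l}$. So $\tilde\Psi$ is meromorphic at 0. The bound on the imaginary axis gives $\lambda\ge-l$. $\square$

**A.2. Behavior at a corner.**

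PROOF OF LEMMA 5.1. Take $x_0=0$ and subtract from $V$ its tangent plane at 0, so that $u_j=\partial_{v_j}V$ for $j=1,2$. All statements below refer to a small neighborhood of 0.

By (3) and (6), $\{u_1=u_2=0\}$ is the cone $C_0$ generated by $-v_1$ and $-v_2$. It misses $\mathcal W^\circ$, because $\Delta V\ge2\varphi>0$ there. Hence $0\in\partial\mathcal W$, and $\mathcal W$ agrees locally with a cone $T$ bounded by two rays.

At each point of these rays $u_1u_2=0$, and both factors vanish only on $C_0$. So on each open ray, each $u_j$ is either identically zero or everywhere positive. Suppose that $u_2>0$ on both rays. Then $-v_2\notin T$, so the ray (6) from a point of $\Gamma_2\setminus\{0\}$ leaves $T$ near 0, at a point where $u_2=0<u_1$. This is a contradiction, and the same argument applies to $u_1$. We can therefore label the rays $\tau_1,\tau_2$ so that $u_j=0$ on $\tau_j$. We use the same symbols for their unit directions.

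*Blow-up.* Let $V_0$ be a subsequential $C^1_{\rm loc}$ limit of $r^{-2}V(r\,\cdot)$ as $r\downarrow0$. Its Hessian is bounded. By (8), $\Delta V_0=2\varphi(0)$ in $T^\circ$, and $\partial_{v_j}V_0=0$ on $\tau_j$. So $(V_0)_{zz}$ is bounded and holomorphic in $T^\circ$, with values in a line along each ray. As a function of $\log z$, it extends by repeated reflection to an entire function of at most linear growth. This function is bounded on horizontal lines, so it is constant. Thus $V_0$ is quadratic on $T$, with a Hessian $H\ge0$ satisfying

$$\operatorname{tr}H=2\varphi(0),\qquad \tau_1\cdot Hv_1=0,\qquad\tau_2\cdot Hv_2=0. \tag{19}$$

These equations determine $H$ unless the last two are proportional. Since $v_1$ and $v_2$ are independent, that happens only if $\tau_1\parallel v_2$ and $\tau_2\parallel v_1$. We call this the *exceptional case*.

Label so that $Hv_2\ne0$. We will show that $\Gamma_2$ is then a segment of $\partial\mathcal W$. This suffices. Indeed, if $Hv_1\ne0$, the same argument applies to $\Gamma_1$. If $Hv_1=0$, then $H$ has rank one, and (19) forces $\tau_2\parallel v_1$.

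*A barrier.* Choose orthonormal coordinates $(x,y)$ in which $\tau_2$ is the positive $x$-axis and $T\subset\{y\ge0\}$. Then $Hv_2=(0,c_0)$ with $c_0>0$. Fix $c>0$ with $3c\le c_0$ and $6c<\varphi(0)|\det(v_1,v_2)|$. Fix a small $\varepsilon\le\frac14$, and then a small $r$ from the blow-up sequence. On $T_r=T\cap\{|x|\le r,\ y\le\varepsilon r\}$ define

$$\beta=cy+\frac c{\varepsilon r}y^2-\frac{8c\varepsilon}r\big((|x|-r/2)^+\big)^2 .$$

Then $\beta\le2cy$, $|\nabla\beta|\le5c$ and $\Delta\beta\ge c/(\varepsilon r)$. Also $\beta\le0$ where $y=0$ or $|x|=r$. On the top side, convergence to $V_0$ gives $u_2\ge2cy$. Thus $u_2\ge\beta$ on the bottom, top and vertical sides of $T_r$. Outside the exceptional case the blow-up is unique, so $u_2=c_0y+o(|x|+y)$, and $u_2\ge\beta$ on $\tau_1\cap T_r$ as well.

For $0<\lambda<c$, consider a minimum point of $u_2-\beta-\lambda x$ on $T_r$. It is not an interior point with $u_1>0$, because the function is strictly superharmonic there by Lemma 4.2. Nor is it an interior point with $u_1=0$. At such a point, (8) shows that $V$ is $C^2$, with a Hessian that annihilates $v_1$ and has trace at least $\varphi(0)$. This gives $|\nabla u_2|>6c$.

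In the exceptional case the minimum point is also not on the open part of $\tau_1\cap T_r$. To see this, note that $u_2>0$ on $\tau_1$, by convergence to $V_0$. Hence $u_1$ is $C^1$ up to that ray, and there

$$\partial_xu_2=\pm\partial_{v_1}u_2=\pm\partial_{v_2}u_1=0 .$$

For small $\varepsilon$ we also have $\partial_x\beta=0$ there. The function thus decreases in the $x$-direction, which points into $T$.

In every case the minimum is attained where $u_2\ge\beta$. Letting $\lambda\downarrow0$ gives $u_2\ge\beta$ on $T_r$, and so $u_2\ge cy$ near 0. Therefore $\Gamma_2\subset\{y=0\}$ near 0. $\square$
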